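\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Ch}{{\widehat{\mathbb C}}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Julia sets and limit sets]{Julia sets, Kleinian limit sets and the Mandelbrot set are nowhere diffeomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Sullivan's dictionary, symmetries of Julia sets, Kleinian groups, Poincar\'e functions, Mandelbrot set}
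\subjclass[2020]{Primary: 37F10. Secondary: 30F40, 37F31}

\begin{abstract}
We prove that no $C^1$ diffeomorphism carries an open piece of the Julia set of a rational map onto an open piece of the limit set of a finitely generated Kleinian group, unless these sets are circles, circular arcs or the whole sphere. Neither hyperbolicity nor geometric finiteness is assumed. The same conclusion holds for quasiconformal maps of small dilatation. For convex cocompact groups and maps of the whole sphere, the bound on the dilatation does not depend on the rational map. We also show that no open piece of the boundary of the Mandelbrot set is diffeomorphic to an open piece of a Julia set or of a limit set.
\end{abstract}

\maketitle

\section{Introduction}

We determine when the Julia set of a rational map and the limit set of a finitely generated Kleinian group are locally diffeomorphic: this happens only in the obvious cases. The proof needs much less than smoothness, since a derivative at one suitable point is enough. In Theorem~\ref{thm:gap} we drop differentiability altogether and assume instead that the quasiconformal dilatation is small.

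We start with some terminology. All rational maps $f$ have degree at least $2$, and $J_f\subset\Ch$ denotes the Julia set. All Kleinian groups $\Gamma\subset\PSL_2(\C)$ are non-elementary, and $\Lambda_\Gamma$ denotes the limit set. A closed subset of $\Ch$ is \emph{round} if it is a circle, an arc of a circle, or $\Ch$. A \emph{local equivalence} from a closed set $X$ to a closed set $Y$ is a homeomorphism $\sigma:U\to V$ between connected open subsets of $\Ch$ such that
\[
\sigma(X\cap U)=Y\cap V\neq\emptyset .
\]
We call it $C^1$ (or real-analytic) if $\sigma$ and $\sigma^{-1}$ are. Finally, a point $x\in J_f$ is \emph{conical} if there are $r_k\to0$ and integers $n_k$ such that, in a local coordinate, the maps $z\mapsto f^{n_k}(x+r_kz)$ converge locally uniformly on the unit disc $\D$ to a non-constant map. Repelling periodic points are conical, so conical points are dense in $J_f$.

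\begin{theorem}\label{thm:main}
Let $f$ be a rational map, let $\Gamma$ be a finitely generated Kleinian group, and let $\sigma$ be a local equivalence from $J_f$ to $\Lambda_\Gamma$. If $\sigma$ has an invertible real derivative at one conical point, then $J_f$ is round.

Moreover, a $C^1$ local equivalence from $J_f$ to $\Lambda_\Gamma$ exists if and only if one of the following holds:
\begin{enumerate}
\item[(i)] $J_f=\Lambda_\Gamma=\Ch$;
\item[(ii)] $\Lambda_\Gamma$ is a circle, and $J_f$ is a circle or an arc of a circle.
\end{enumerate}
\end{theorem}

Julia sets and limit sets of finitely generated groups correspond to each other in Sullivan's dictionary \cite{Su}, and it is a basic problem to decide how far their geometry tells them apart. So far the problem has been studied mainly up to quasiconformal maps, one topological type at a time. Bonk, Lyubich and Merenkov \cite{BLM} separated the postcritically finite Sierpi\'nski carpet Julia sets from carpet limit sets. Lodge, Lyubich, Merenkov and Mukherjee \cite{LLMM} found Julia sets homeomorphic to Apollonian-type gaskets, and Luo and Zhang \cite{LZ} proved quasiconformal non-equivalence for classes of gaskets. In general, however, quasiconformal geometry cannot separate the two families. Quasicircles and Cantor sets occur in both, and Luo, Mj and Mukherjee \cite{LMM} showed that the Julia set of $z^2-3/4$ is quasiconformally equivalent to a limit set.

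Local conformal maps between two Julia sets have been studied by Levin \cite{Le}, Levin and Przytycki \cite{LP}, Dujardin, Favre and Gauthier \cite{DFG}, and Ji and Xie \cite{JX}. The rigidity theorems of the last three papers assume either that the measures of maximal entropy are respected or that the dynamics is restricted in some way. Theorem~\ref{thm:main} compares the two sides of the dictionary as bare sets. It allows Cremer points and rotation domains on one side, and cusps and degenerate ends on the other.

\begin{remark}\label{rem:sharp}
Theorem~\ref{thm:main} covers Cantor sets on a circle. Thus the Julia set of $z^2+c$ with $c<-2$ is nowhere diffeomorphic to the limit set of a finitely generated Fuchsian group. On the other hand, the bi-Lipschitz type of the sets does not suffice to separate them. By a theorem of Falconer and Marsh \cite{FM}, a hyperbolic Julia set which is a Jordan curve is bi-Lipschitz equivalent to every convex cocompact quasi-Fuchsian limit curve of the same Hausdorff dimension.
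\end{remark}

Although quasiconformal equivalences exist, they cannot be close to conformal.

\begin{theorem}\label{thm:gap}
Let $\Gamma$ be a finitely generated Kleinian group.
\begin{enumerate}
\item[(i)] If $f$ is a rational map and $J_f$ is not round, then there is $K=K(f,\Gamma)>1$ such that no local equivalence from $J_f$ to $\Lambda_\Gamma$ is $K$-quasiconformal.
\item[(ii)] If $\Gamma$ is convex cocompact and $\Lambda_\Gamma$ is not round, then there is $K=K(\Gamma)>1$ such that no $K$-quasiconformal homeomorphism of $\Ch$ carries the Julia set of a rational map, of any degree, onto $\Lambda_\Gamma$.
\end{enumerate}
\end{theorem}

Part (ii) should be compared with the theorems of Lindsey \cite{Li} and of Bishop and Pilgrim \cite{BP}, by which Julia sets approximate every plane continuum in the Hausdorff metric. We do not know whether the constant in (i) can always be taken independent of $f$ when $\Lambda_\Gamma$ is not round, and we make no claim about infinitely generated groups.

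Here is an outline of the argument. Magnifying $J_f$ at a repelling periodic point produces the set $\Phi^{-1}(J_f)$, where $\Phi$ is the Poincar\'e function. We have no control over the corresponding point of $\Lambda_\Gamma$. However, Ahlfors' finiteness theorem shows that a nowhere dense magnification of $\Lambda_\Gamma$ is either invariant under a flow or a M\"obius image of $\Lambda_\Gamma$. In the second case the branches of $\Phi^{-1}\circ\Phi$ become local symmetries of $\Lambda_\Gamma$. We prove that such symmetries are M\"obius maps. Then $\Phi$ is periodic, and a theorem of Ritt shows that $J_f$ is round.

The rigidity of the symmetries rests on a device of Levin \cite{Le}, used for two different dynamical systems in \cite[Proposition~5.2]{GNY}. One composes a local map with contractions on one side and expansions on the other, and shows that the resulting convergent sequence is eventually constant. Magnification at a point of differentiability is a standard tool for M\"obius groups; see Tukia \cite{Tu}.

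The same methods apply to the Mandelbrot set $\cM$. Ghioca, Krieger and Nguyen \cite{GKN} proved that $\cM$ is not the filled Julia set of a polynomial, and Luo \cite{Lu} proved local rigidity results for $\partial\cM$ under conformal maps.

\begin{theorem}\label{thm:M}
There is no $C^1$ local equivalence from $\partial\cM$ to the Julia set of a rational map, or to the limit set of a finitely generated Kleinian group.
\end{theorem}

We also obtain the local smooth classification of limit sets.

\begin{theorem}\label{thm:two}
Let $\Gamma_1$ and $\Gamma_2$ be finitely generated Kleinian groups with $\Lambda_{\Gamma_1}$ not round. There is a $C^1$ local equivalence from $\Lambda_{\Gamma_1}$ to $\Lambda_{\Gamma_2}$ if and only if $\Gamma_2$ is commensurable with a conjugate of $\Gamma_1$ by a M\"obius or anti-M\"obius map.
\end{theorem}

Sections~\ref{sec:julia} and~\ref{sec:limit} describe the magnifications of Julia sets and of limit sets. Section~\ref{sec:mobius} shows that real-analytic local equivalences between limit sets are M\"obius or anti-M\"obius maps, and deduces Theorem~\ref{thm:two}. Theorems~\ref{thm:main} and~\ref{thm:gap} are proved in Section~\ref{sec:end}, and Theorem~\ref{thm:M} in Section~\ref{sec:M}.

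\section{Magnifications of a Julia set}\label{sec:julia}

We write $D(p,r)$ for the Euclidean disc of centre $p$ and radius $r$. Closed subsets of $\Ch$ converge in the Hausdorff metric.

\subsection{Self-similar sets}
We use the following elementary fact several times. Let $X\subset\C$ be closed and unbounded, and let $h_n$ be local equivalences from $X$ to closed sets $Y_n$, whose domains exhaust $\C$. If $h_n$ converges locally uniformly to a homeomorphism $h$ of $\C$, then
\begin{equation}\label{eq:conv}
Y_n\longrightarrow h(X)\cup\{\infty\}.
\end{equation}
Indeed, by a winding number argument, every compact subset of $\C$ is covered by $h_n(D(0,R))$ for some fixed $R$ and all large $n$.

A closed set $X$ is \emph{ruled} at $p\in X$ if some $C^1$ diffeomorphism from a neighbourhood of $p$ onto a rectangle $I\times I'$ carries $X$ to a set of the form $I\times S$. This condition is open in $p$ and invariant under $C^1$ local equivalences. It holds if $X$ is invariant under a smooth flow which is not stationary at $p$.

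\begin{lemma}\label{lem:zoom}
Let $X\subset\C$ be closed and unbounded, with $\lambda X=X$ for some $\lambda$ with $|\lambda|>1$. Let $n\to\infty$ along a sequence for which $(\lambda/|\lambda|)^n\to1$.
\begin{enumerate}
\item[(a)] Let $h$ be a $C^1$ local equivalence from $X$ to $Y$ with $h(0)=0$, and put $L=Dh(0)$. Then $|\lambda|^nh(\lambda^{-n}z)\to L(z)$ in $C^1$ on compact sets, and $|\lambda|^nY\to L(X)\cup\{\infty\}$.
\item[(b)] If $X$ is ruled at $0$, then $X$ is invariant under a real line of translations.
\item[(c)] If $X$ lies in a $C^1$ curve near $0$, then $X$ lies in a line.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion of (a) follows from the continuity of $Dh$, and the second from \eqref{eq:conv}. For (b) and (c), apply (a) to a chart $h$ which straightens $X$, respectively the curve. Then $L(X)$ is a union of horizontal lines, respectively a subset of one line.
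\end{proof}

\subsection{Poincar\'e functions}
We refer to \cite{Mi} for the basic facts on rational maps. Let $x$ be a repelling periodic point of $f$, of period $k$ and multiplier $\lambda$. A \emph{Poincar\'e function} at $x$ is a meromorphic function $\Phi$ on $\C$, injective near $0$, such that
\[
\Phi(0)=x,\qquad \Phi(\lambda z)=f^k(\Phi(z)).
\]
It is transcendental because $\deg f\geq2$. The set $E=\Phi^{-1}(J_f)$ is closed, perfect and unbounded, and $\lambda E=E$.

A \emph{deck germ} of $\Phi$ is a germ $\varphi$ of a biholomorphism, at a point of $E$, such that $\Phi\circ\varphi=\Phi$. Deck germs are local equivalences from $E$ to itself.

Ritt \cite{Ri} proved that if a non-constant periodic meromorphic function satisfies $\Phi(\lambda z)=R(\Phi(z))$ with $R$ rational of degree at least $2$, then $R$ is conjugate to a power map, to a Chebyshev polynomial up to sign, or to a Latt\`es map. In all these cases the Julia set is round.

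\begin{lemma}\label{lem:deck}
If all deck germs of $\Phi$ are affine, then $J_f$ is round.
\end{lemma}

\begin{proof}
Since $J_f$ is uncountable, it contains a point which is not a critical value of $\Phi$ and has infinitely many preimages. Any two of these preimages are related by a deck germ. So the group of affine maps preserving $\Phi$ is infinite. The stabilizer of a point in this group is finite, because $\Phi$ has finite local degree. An affine group without non-trivial translations is abelian and fixes a point. Hence $\Phi$ is periodic, and Ritt's theorem applies.
\end{proof}

We also need the following theorem of Eremenko and van Strien \cite{EvS}, which extends work of Fatou: if a non-empty relatively open subset of $J_f$ lies in a smooth curve, then $J_f$ lies in a circle. A Julia set in a circle is the whole circle, an arc, or a Cantor set. The next lemma is essentially known (compare \cite{LP,EvS}).

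\begin{lemma}\label{lem:Jruled}
If $J_f$ is ruled at some point, then it is round.
\end{lemma}

\begin{proof}
We may assume that the point is a repelling periodic point. By Lemma~\ref{lem:zoom}(b), after a rotation of the variable we have $E=\R+iS$ with $S\subset\R$ closed. If $S$ has interior, then $J_f=\Ch$. If $S$ has an isolated point, then an open subset of $J_f$ is an analytic arc, so $J_f$ is a circle or an arc.

Otherwise $S$ is perfect and totally disconnected. A deck germ $\varphi$ then maps horizontal segments in $E$ into horizontal lines, so $\operatorname{Im}\varphi'$ vanishes on $E$. On each vertical segment in its domain near the base point, this real-analytic function has non-isolated zeros. Thus $\varphi'$ is real, hence constant, and Lemma~\ref{lem:deck} applies.
\end{proof}

\section{Magnifications of a limit set}\label{sec:limit}

In this section $\Gamma$ is a finitely generated Kleinian group, $\Lambda=\Lambda_\Gamma$ and $\Omega=\Ch\setminus\Lambda$. The set $\Lambda$ is perfect, and it is nowhere dense unless $\Lambda=\Ch$. The pairs of fixed points of loxodromic elements of $\Gamma$ are dense in $\Lambda\times\Lambda$. In a coordinate in which such an element is $z\mapsto\lambda z$ with $|\lambda|>1$, Lemma~\ref{lem:zoom} applies to $\Lambda\cap\C$.

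\subsection{M\"obius symmetries}
Let $G\subset\PSL_2(\C)$ be the stabilizer of $\Lambda$. The second assertion below is classical.

\begin{lemma}\label{lem:Lruled}
If $\Lambda$ is ruled at some point, then it is a circle or $\Ch$. If $\Lambda$ is not round, then $G$ is discrete.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:zoom}(b) at a loxodromic fixed point where $\Lambda$ is ruled. It gives a parabolic one-parameter subgroup of $G$. Conjugating by an element of $\Gamma$ gives a second one with a different fixed point. In a suitable coordinate they are generated by $\partial_z$ and $cz^2\partial_z$, with $c\neq0$. If $c$ is real they generate $\PSL_2(\R)$, so $\Lambda$ is a circle or has interior. If $c$ is not real, then the Lie algebra of $G$ contains $cz\partial_z$ and $c\partial_z$, hence all translations, and $\Lambda=\Ch$.

If the closed subgroup $G$ is not discrete, it contains a one-parameter group. This group fixes at most two points, so $\Lambda$ is ruled somewhere.
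\end{proof}

\subsection{Limits of M\"obius images}
Ahlfors' finiteness theorem \cite{Ah,Be} states that $\Omega/\Gamma$ is a finite union of hyperbolic orbifolds of finite area. Its ends are cusps, and each cusp corresponds to a parabolic element of $\Gamma$. This theorem is the only way in which we use finite generation.

\begin{proposition}\label{prop:limits}
Let $M_n$ be M\"obius maps such that $M_n(\Lambda)\to X$, where $X\neq\Ch$ has at least three points. Then one of the following holds:
\begin{enumerate}
\item[(a)] $X$ is invariant under a non-trivial one-parameter group of M\"obius maps;
\item[(b)] there are $\gamma_n\in\Gamma$ such that a subsequence of $M_n\gamma_n$ converges to a M\"obius map $M$; in particular $X=M(\Lambda)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a closed disc $D$ disjoint from $X$, a smaller concentric disc $D'$, and $z_0\in D'$. For large $n$ we have $M_n^{-1}(D)\subset\Omega$. Put $w_n=M_n^{-1}(z_0)$. After passing to a subsequence, the images of $w_n$ in $\Omega/\Gamma$ either converge or tend to a cusp.

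In the first case choose $\gamma_n$ with $\gamma_n^{-1}(w_n)\to w\in\Omega$, and put $N_n=M_n\gamma_n$. Suppose that $N_n$ has no convergent subsequence. After a further extraction there are points $a,b$ such that $N_n\to b$ locally uniformly off $a$, and $N_n^{-1}\to a$ locally uniformly off $b$. We have $a\in\Lambda$, since otherwise $X=\{b\}$. We have $b\in X$, since $\Lambda\neq\{a\}$. Thus $z_0\neq b$, and $w=\lim N_n^{-1}(z_0)=a$ lies in $\Lambda$. This contradiction proves (b).

In the second case, the sets $M_n^{-1}(D')$ have bounded diameter in the hyperbolic metric of $\Omega$, so their images tend to the cusp uniformly. Hence there are parabolic elements $\gamma_n\in\Gamma$ whose hyperbolic displacement tends to $0$ uniformly on $M_n^{-1}(D')$. The sets $M_n(\Lambda)$ contain three points which converge to distinct limits. So the hyperbolic metric of $M_n(\Omega)$ is at least a fixed multiple of the spherical metric. Therefore $P_n=M_n\gamma_nM_n^{-1}$ tends to the identity on $D'$, and hence in $\PSL_2(\C)$.

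Write $P_n=\exp(t_n\xi_n)$ with $\|\xi_n\|=1$ and $0<t_n\to0$, and assume that $\xi_n\to\xi$. For each $t\in\R$, suitable powers of $P_n$ converge to $\exp(t\xi)$. Since $P_n$ preserves $M_n(\Lambda)$, the map $\exp(t\xi)$ preserves $X$.
\end{proof}

\subsection{Convex cocompact subgroups}
Put $A_{p,r}(z)=(z-p)/r$. Let $\Gamma_0\subset\Gamma$ be a convex cocompact subgroup with limit set $\Lambda_0\subset\C$, and fix $r_1>0$. For $p\in\Lambda_0$ and $0<r\leq r_1$, the point $(p,r)$ of the upper half-space lies at bounded distance from the convex hull of $\Lambda_0$, hence from the $\Gamma_0$-orbit of $(0,1)$. So there is a compact set $\cK\subset\PSL_2(\C)$ such that
\begin{equation}\label{eq:frames}
A_{p,r}\in\cK\,\Gamma_0\qquad\text{for all }p\in\Lambda_0,\ 0<r\leq r_1 .
\end{equation}

The following lemma takes the place of Levin's finiteness theorem.

\begin{lemma}\label{lem:discrete}
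Assume that $\Lambda$ is not round. Let $\eta_n$ be $C^1$ local equivalences from $\Lambda$ to itself, defined on a fixed neighbourhood of $\Lambda_0$, which tend to the identity in $C^1$. Then $\eta_n$ fixes $\Lambda_0$ pointwise for all large $n$.
\end{lemma}

\begin{proof}
Since $G$ is discrete and $\cK$ is compact, there is $t>0$ such that no set $M(\Lambda)$ with $M\in\cK$ is invariant under a translation of length $t$.

Suppose that $\eta_n(p_n)\neq p_n$, with $p_n\in\Lambda_0$, for infinitely many $n$. Put $r_n=|\eta_n(p_n)-p_n|/t$, which tends to $0$, and $A_n=A_{p_n,r_n}$. The map $A_n\eta_nA_n^{-1}$ moves $0$ by the distance $t$, and its derivative tends to the identity uniformly on compact sets. So a subsequence converges to a translation of length $t$. By \eqref{eq:frames} we may assume that $A_n(\Lambda)\to M(\Lambda)$ with $M\in\cK$. The translation then preserves $M(\Lambda)$, a contradiction.
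\end{proof}

\section{From local equivalences to M\"obius maps}\label{sec:mobius}

In this section $\Lambda_1$ and $\Lambda_2$ are the limit sets of finitely generated Kleinian groups $\Gamma_1$ and $\Gamma_2$, and $\Lambda_1$ is not round.

\begin{theorem}\label{thm:mobius}
Let $\varphi:U\to V$ be a real-analytic local equivalence from $\Lambda_1$ to $\Lambda_2$. If $\Lambda_1$ lies in a circle, assume that $\varphi$ is holomorphic. Then $\varphi$ is the restriction of a M\"obius or anti-M\"obius map.
\end{theorem}

The proof starts with a renormalization, for which $C^1$ regularity is enough.

\begin{lemma}\label{lem:renorm}
Let $\varphi:U\to V$ be a $C^1$ local equivalence from $\Lambda_1$ to $\Lambda_2$. Let $g\in\Gamma_1$ be loxodromic with repelling fixed point in $U$. Choose M\"obius coordinates in which $g(z)=\lambda z$, $|\lambda|>1$, and $\varphi(0)=0$. Put $N=D\varphi(0)$ and $N(\infty)=\infty$. Then there are $\gamma_n\in\Gamma_2$ and a M\"obius map $M$ such that $N(\Lambda_1)=M(\Lambda_2)$ and, along a subsequence,
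\[
N^{-1}M\gamma_n^{-1}\varphi g^{-n}\longrightarrow\id
\]
in $C^1$ on compact subsets of $\C$.
\end{lemma}

\begin{proof}
Put $M_n(z)=|\lambda|^nz$. By Lemma~\ref{lem:zoom}(a), along a subsequence we have $M_n\varphi g^{-n}\to N$ and $M_n(\Lambda_2)\to N(\Lambda_1)$. By Lemma~\ref{lem:Lruled}, the set $N(\Lambda_1)$ is not ruled at any finite point. So case (b) of Proposition~\ref{prop:limits} holds, and we may assume that $M_n\gamma_n\to M$. It remains to write
\[
\gamma_n^{-1}\varphi g^{-n}=(M_n\gamma_n)^{-1}(M_n\varphi g^{-n}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mobius}]
Replacing $\varphi$ and $\Gamma_2$ by their complex conjugates if necessary, we assume that $\varphi$ preserves orientation. Choose $g$ and the coordinates as in Lemma~\ref{lem:renorm}.

High powers of finitely many loxodromic elements with distinct fixed points generate a Schottky group. Its limit set contains these fixed points and lies close to them. So $\Gamma_1$ has a Schottky subgroup whose limit set $\Lambda_0$ lies in $\C$, and does not lie in a circle unless $\Lambda_1$ does. Let $D$ be a disc centred at $0$ which contains $\Lambda_0$. The maps in Lemma~\ref{lem:renorm} are local equivalences from $\Lambda_1$ to itself. By Lemma~\ref{lem:discrete}, for some large $n$ we have $g^{-n}(D)\subset U$ and
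\begin{equation}\label{eq:agree}
\varphi\circ g^{-n}=\gamma_nM^{-1}N\qquad\text{on }\Lambda_0 .
\end{equation}

Suppose first that $\Lambda_1$ lies in a circle. This circle is a line through $0$, on which $N$ agrees with a complex-linear map. So the holomorphic map $\varphi$ agrees with a M\"obius map on the perfect set $g^{-n}(\Lambda_0)$, and therefore on $U$.

Suppose now that $\Lambda_1$ does not lie in a circle. Then $\Lambda_0$ is not contained in a proper real-analytic subset of $D$. Indeed, such a subset is a smooth curve away from a discrete set, and Lemma~\ref{lem:zoom}(c), applied to the Schottky group, would place $\Lambda_0$ in a circle. Hence \eqref{eq:agree} holds on all of $D$. So the Beltrami coefficient of $\varphi$ is constant near $0$ in the chosen coordinate, and by analytic continuation it is constant on $U\setminus\{\infty\}$.

Apply this to two elements $g_1,g_2$ with different attracting fixed points, and let $z_1,z_2$ be the corresponding coordinates. The Beltrami differential of $\varphi$ equals
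\[
c_1\,\frac{d\bar z_1}{dz_1}=c_2\,\frac{d\bar z_2}{dz_2}
\]
with constants $c_1,c_2$. If these are non-zero, then $dz_1/dz_2$ has locally constant argument, so it is constant. This is impossible, because $z_1$ and $z_2$ have different poles. Therefore $\varphi$ is holomorphic, $N$ is complex-linear, and \eqref{eq:agree} shows that $\varphi$ is a M\"obius map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Commensurable groups have the same limit set, which gives one implication. Conversely, given a $C^1$ local equivalence, Lemma~\ref{lem:renorm} gives $\Lambda_2=M^{-1}N(\Lambda_1)$. If $\Lambda_1$ lies in a circle, we may replace $N$ by a complex-linear map. Otherwise Theorem~\ref{thm:mobius} shows that $M^{-1}N$ is a M\"obius or anti-M\"obius map. After conjugating we may thus assume that $\Lambda_1=\Lambda_2$.

Both groups then lie in the stabilizer $G$, which is discrete and has the same limit set. The area of $\Omega/\Gamma_i$ is finite and equals $[G:\Gamma_i]$ times the area of $\Omega/G$. So both indices are finite.
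\end{proof}

\section{End of the proof of Theorems~\ref{thm:main} and~\ref{thm:gap}}\label{sec:end}

Theorem~\ref{thm:main} and Theorem~\ref{thm:gap}(i) both follow from the next statement.

\begin{proposition}\label{prop:core}
Let $\Lambda$ be the limit set of a finitely generated Kleinian group, and let $X$ be a limit of M\"obius images of $\Lambda$. If there is a $C^1$ local equivalence from $J_f$ to $X$, then $J_f$ is round.
\end{proposition}

\begin{proof}
Suppose that $J_f$ is not round. Take a repelling periodic point in the domain of the equivalence, a Poincar\'e function $\Phi$ at this point, and $E=\Phi^{-1}(J_f)$. By Lemma~\ref{lem:zoom}(a) there is an invertible real-linear map $L$ such that $L(E)\cup\{\infty\}$ is a limit of M\"obius images of $X$, and hence of $\Lambda$.

The map $\Phi$ is locally invertible off a discrete set, and $E$ is perfect. So by Lemma~\ref{lem:Jruled} the set $E$ is nowhere ruled. By Proposition~\ref{prop:limits}, after conjugating the group we have
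\[
\Lambda=L(E)\cup\{\infty\}.
\]
In particular $\Lambda$ is not round. If $\Lambda$ lies in a circle, then $E$ lies in a line through $0$, and we may take $L$ to be complex-linear.

Let $\varphi$ be a deck germ of $\Phi$. Then $L\varphi L^{-1}$ is an orientation-preserving real-analytic local equivalence from $\Lambda$ to itself, and it is holomorphic if $\Lambda$ lies in a circle. By Theorem~\ref{thm:mobius} it is the germ of a M\"obius map $P$. The identity
\[
\Phi\circ L^{-1}\circ P=\Phi\circ L^{-1}
\]
holds on an open set, hence on $\C\setminus\{P^{-1}(\infty)\}$ by analytic continuation. If $P^{-1}(\infty)$ were finite, then $\Phi$ would have a limit at $\infty$. But $\Phi$ is transcendental. So $P$ is affine, and the holomorphic germ $\varphi=L^{-1}PL$ is affine too. This contradicts Lemma~\ref{lem:deck}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose coordinates in which the conical point and its image are $0$, and put $L=D\sigma(0)$. Let $\Psi$ be the non-constant limit of $f^{n_k}(r_kz)$ on $\D$. By Hurwitz's theorem and the complete invariance of $J_f$, the sets $r_k^{-1}J_f$ converge inside $\D$ to $\Psi^{-1}(J_f)$, which is perfect and contains $0$. Moreover $r_k^{-1}\sigma(r_kz)\to L(z)$ locally uniformly. Hence any subsequential limit $X$ of $r_k^{-1}\Lambda_\Gamma$ satisfies
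\[
X\cap L(\D)=L(\Psi^{-1}(J_f)).
\]
A local branch of $L\circ\Psi^{-1}$ is then a $C^1$ local equivalence from $J_f$ to $X$. By Proposition~\ref{prop:core}, $J_f$ is round.

If $\sigma$ is $C^1$, it follows that $\Lambda_\Gamma$ is ruled somewhere. So it is a circle or $\Ch$ by Lemma~\ref{lem:Lruled}, and comparing interiors gives (i) or (ii). The converse is clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}(i)]
Suppose that $\sigma_n$ are $K_n$-quasiconformal local equivalences, with $K_n\to1$. The critical orbits of $f$ contain only finitely many cycles. Fix a repelling periodic point $x$ outside these orbits, with multiplier $\lambda$, Poincar\'e function $\Phi$, and $E=\Phi^{-1}(J_f)$.

The iterated preimages of $x$ are dense in $J_f$. So some inverse branch $\beta_n$ of an iterate of $f$, univalent near $x$, sends $x$ into the domain of $\sigma_n$. For $m_n$ large, the map $z\mapsto\sigma_n\beta_n\Phi(\lambda^{-m_n}z)$ is a $K_n$-quasiconformal local equivalence from $E$ to $\Lambda_\Gamma$, defined on $D(0,n)$. Compose it with a M\"obius map $M_n$ so that it omits $\infty$ and fixes $0$ and $1$. By the compactness of normalized quasiconformal maps, these maps converge to the identity of $\C$. By \eqref{eq:conv} we get $M_n(\Lambda_\Gamma)\to E\cup\{\infty\}$, which contradicts Proposition~\ref{prop:core}.
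\end{proof}

In the rest of this section $\Gamma$ is convex cocompact and $\Lambda=\Lambda_\Gamma$ is not round. We normalize so that $\Lambda\subset\C$ and $\diam\Lambda=1$, and we use \eqref{eq:frames} with $\Gamma_0=\Gamma$ and $r_1=2$. Since $G$ is discrete, there is $\varepsilon\in(0,1)$ such that, for $p\in\Lambda$, $r\leq2$ and $\gamma\in G$,
\begin{equation}\label{eq:unif}
|\gamma(z)-z|\leq\varepsilon r\ \text{ on }D(p,r)\quad\Longrightarrow\quad\gamma=\id .
\end{equation}

\begin{lemma}\label{lem:qcrigid}
There is $K_0>1$ such that every $K_0$-quasiconformal local equivalence $\varphi$ from $\Lambda$ to itself agrees on $\Lambda$, near each point of $\Lambda$ in its domain, with an element of $G$.
\end{lemma}

\begin{proof}
We claim that there are $K_0>1$ and $R>3$ with the following property. If $q\in\Lambda$, $r\leq1$, and $\varphi$ is defined on $D(q,Rr)$ with $\diam\varphi(D(q,Rr))\leq1$, then some $\gamma(q,r)\in G$ satisfies
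\begin{equation}\label{eq:near}
|\gamma(q,r)^{-1}\varphi(z)-z|\leq\varepsilon r/4\qquad\text{on }D(q,3r).
\end{equation}

Otherwise take counterexamples $\varphi_n,q_n,r_n$ with $K_0\to1$ and $R\to\infty$. Put $A_n=A_{q_n,r_n}$ and $A_n'=A_{\varphi_n(q_n),r_n'}$, where $r_n'=|\varphi_n(q_n+r_n)-\varphi_n(q_n)|$. By \eqref{eq:frames} write $A_n=M_n\gamma_n$ and $A_n'=M_n'\gamma_n'$. After extraction, $M_n\to M$, $M_n'\to M'$, and $A_n'\varphi_nA_n^{-1}$ converges to a rotation $T$. Then $TM(\Lambda)=M'(\Lambda)$, so $\delta=M'^{-1}TM$ lies in $G$. The elements $\delta_n=\gamma_n'^{-1}\delta\gamma_n$ of $G$ satisfy $A_n'\delta_nA_n^{-1}\to T$. Hence $A_n\delta_n^{-1}\varphi_nA_n^{-1}\to\id$, a contradiction. This proves the claim.

Suppose that $|q-q'|\leq r$ and $r/2\leq r'\leq r$. By \eqref{eq:near}, the element $\gamma(q',r')^{-1}\gamma(q,r)$ moves the points of $D(q',r/2)$ by at most $\varepsilon r/2$. By \eqref{eq:unif} it is the identity. So for $p\in\Lambda$ in the domain of $\varphi$ and $r_0$ small, we have $\gamma(q,r)=\gamma(p,r_0)$ for all $q\in\Lambda\cap D(p,r_0)$ and $r\leq r_0$. Letting $r\to0$ in \eqref{eq:near} gives $\varphi(q)=\gamma(p,r_0)(q)$.
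\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}(ii)]
Suppose that $\sigma_n(J_{f_n})=\Lambda$, where $\sigma_n$ is $K_n$-quasiconformal and $K_n\to1$. The map $u_n=\sigma_nf_n\sigma_n^{-1}$ is $K_n^2$-quasiregular and satisfies $u_n^{-1}(\Lambda)=\Lambda$. It is not injective on $\Lambda$.

\emph{Step 1: for large $n$, the map $u_n$ has no branch point on $\Lambda$.} Near such a point write $u_n=h_n'^{-1}\circ z^{m_n}\circ h_n$, where $m_n\geq2$ and $h_n,h_n'$ are $K_n$-quasiconformal charts centred at the point and at its image. Dilate the two charts by $t_n$ and $t_n^{m_n}$, with $t_n\to\infty$ fast enough. After extraction, and up to similarities at the source, the dilated charts converge to affine maps. So by \eqref{eq:frames} the two images of $\Lambda$ converge, inside $\C$, to M\"obius images $\Lambda'$ and $\Lambda''$ of $\Lambda$.

If $m_n\to\infty$, then $\Lambda'$ is invariant under all rotations about $0$, contrary to Lemma~\ref{lem:Lruled}. Otherwise we may assume that $m_n=m$. Then $z^m$ restricts to a local equivalence from $\Lambda'$ to $\Lambda''$, contrary to Theorem~\ref{thm:mobius}.

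\emph{Step 2: choice of a scale.} Let $\rho_n$ be the supremum of all $r$ such that, for every $q\in\Lambda$, the map $u_n$ agrees on $\Lambda\cap D(q,r)$ with an element of $G$. For large $n$ we have $\rho_n>0$, by Step 1, Lemma~\ref{lem:qcrigid} and compactness. Also $\rho_n\leq1$, since $u_n$ is not injective on $\Lambda$. Choose $q_n\in\Lambda$ such that $u_n$ agrees with no element of $G$ on $\Lambda\cap D(q_n,2\rho_n)$.

Put $A_n=A_{q_n,\rho_n}$, $v_n=A_nu_nA_n^{-1}$ and $\Lambda_n=A_n(\Lambda)$. By \eqref{eq:frames} we may assume that $\Lambda_n$ converges to a M\"obius image $\Lambda'$ of $\Lambda$. For $z\in\Lambda'\cap\C$ and large $n$, let $\gamma_{z,n}\in A_nGA_n^{-1}$ be the element which agrees with $v_n$ on $\Lambda_n\cap D(z,1/2)$.

\emph{Step 3: continuation.} Quasiregular maps of bounded dilatation which omit three uniformly separated points form a normal family. This follows from Montel's theorem and Sto\"ilow factorization. In our situation all limits are meromorphic, since $K_n\to1$.

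On a small disc $D$ about $z\in\Lambda'\cap\C$, the map $\gamma_{z,n}^{-1}v_n$ fixes $\Lambda_n\cap D$ pointwise and omits $\Lambda_n\setminus D$. So these maps form a normal family, and they converge to the identity on $D$.

Let $O\subset\C$ be the set of points near which $\gamma_{0,n}^{-1}v_n\to\id$ uniformly. It is open and contains $0$. We show that it is closed, so let $z\in\overline O\cap\C$. If $z\notin\Lambda'$, the maps $\gamma_{0,n}^{-1}v_n$ omit $\Lambda_n$ near $z$, and $z\in O$ by normality and the identity theorem. If $z\in\Lambda'$, then $\gamma_{0,n}^{-1}v_n$ and $\gamma_{z,n}^{-1}v_n$ both tend to the identity on some open set. Hence $\gamma_{0,n}^{-1}\gamma_{z,n}\to\id$, and \eqref{eq:unif} gives $\gamma_{z,n}=\gamma_{0,n}$ for large $n$. Again $z\in O$.

Thus $O=\C$, and for every $z\in\Lambda'\cap\C$ we have $\gamma_{z,n}=\gamma_{0,n}$ when $n$ is large. Finitely many of the discs $D(z,1/2)$ cover $\Lambda_n\cap D(0,2)$ for all large $n$. So $v_n=\gamma_{0,n}$ on this set, which contradicts the choice of $q_n$.
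\end{proof}

\section{Proof of Theorem~\ref{thm:M}}\label{sec:M}

We treat limit sets in Subsection~\ref{sub:ML}. For Julia sets we need a lemma on Fatou components, which is proved in Subsection~\ref{sub:Fatou} and applied in Subsection~\ref{sub:MJ}.

\subsection{The Mandelbrot set and limit sets}\label{sub:ML}
Let $\sigma$ be a $C^1$ local equivalence from $\partial\cM$ to $\Lambda_\Gamma$. Misiurewicz parameters are dense in $\partial\cM$, so there is one, $c\neq-2$, in the domain of $\sigma$. The Julia set $J$ of $z^2+c$ is not round.

Let $\Phi$ be a Poincar\'e function at a point of the repelling cycle on which the critical orbit lands. Let $\lambda$ be the multiplier and $E=\Phi^{-1}(J)$. By Tan Lei's theorem \cite{Ta} there is $a\neq0$ such that $\lambda^n(\cM-c)\to aE\cup\{\infty\}$. Since $E$ is nowhere dense, the sets $\lambda^n(\partial\cM-c)$ have the same limit. Therefore $D\sigma(c)(aE)\cup\{\infty\}$ is a limit of M\"obius images of $\Lambda_\Gamma$. This contradicts Proposition~\ref{prop:core}.

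\subsection{Basins with a smooth side}\label{sub:Fatou}
The following lemma is a one-sided version of a classical result of Fatou \cite{Fa}.

\begin{lemma}\label{lem:fatou}
Let $W$ be a simply connected invariant attracting or parabolic Fatou component of $f$. Assume that all but finitely many points of $\partial W$ lie on an open $C^1$ arc in $\partial W$, one side of which is contained in $W$. Then $f$ has at most two Fatou components.
\end{lemma}

\begin{proof}
Repelling periodic points are dense in $\partial W$, by Przytycki and Zdunik \cite{PZ}. Choose one which lies on an arc as in the statement, with Poincar\'e function $\Phi$ and multiplier $\lambda$. Both $E=\Phi^{-1}(J_f)$ and $\Phi^{-1}(W)$ are forward invariant under multiplication by $\lambda$. Magnifying as in Lemma~\ref{lem:zoom}, we find an open half-plane $H$ with $0\in\partial H\subset E$ and $\Phi(H)\subset W$. The half-plane $\lambda H$ does not meet $\partial H$, so $\lambda^2H=H$.

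Let $R:\D\to W$ be a Riemann map. Then $B=R^{-1}fR$ is a Blaschke product of degree at least $2$. The function $I=R^{-1}\Phi$ maps $H$ into $\D$, and $|I|\to1$ on $\partial H$. By reflection it extends to a neighbourhood of $0$, with $I'(0)\neq0$. So $R=\Phi\circ I^{-1}$ extends near $I(0)$, which is a repelling periodic point of $B$. An arc of $\partial\D$ about $I(0)$ covers $\partial\D$ under some iterate $B^k$, and $B$ has no critical points on $\partial\D$. The equation
\begin{equation}\label{eq:semi}
R\circ B^k=f^k\circ R
\end{equation}
thus extends $R$ meromorphically to a disc $D(0,1+\delta)$.

Outside $\overline\D$ the iterates of $B$ converge locally uniformly to a point $a$ with $|a|\geq1$. Let $\Delta$ be a small closed disc about $a$. For large $k$, all preimages under $B^k$ of a point $w\notin\Delta$ lie in $D(0,1+\delta)$. The values of $f^k\circ R$ at these preimages agree when $w\in\D$, hence for all $w\notin\Delta$ by analytic continuation. So $R$ extends meromorphically to $\Ch\setminus\{a\}$, and \eqref{eq:semi} persists.

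If $|a|=1$, then $R$ is already meromorphic at $a$. If $a$ has a preimage under $B$ other than itself, then \eqref{eq:semi} extends $R$ to $a$. In these two cases $R$ is rational. By \eqref{eq:semi}, the images under $R$ of $\D$ and of $\Ch\setminus\overline\D$ lie in the Fatou set, while $R(\partial\D)\subset J_f$. As $R$ is surjective, there are at most two Fatou components.

In the remaining case we may normalize so that $B(w)=w^d$. By \eqref{eq:semi}, the closed set $R^{-1}(J_f)$ is invariant under multiplication by all $d^k$-th roots of unity, hence under all rotations. So $J_f$ is ruled somewhere, and it is round by Lemma~\ref{lem:Jruled}.
\end{proof}

\subsection{The Mandelbrot set and Julia sets}\label{sub:MJ}
We use the following facts from \cite{DH1,DH2}. Every open set meeting $\partial\cM$ contains a small copy of $\cM$. Each hyperbolic component is bounded by a Jordan curve in $\partial\cM$. This curve lies in a real algebraic curve, so it is smooth outside a finite set. Other hyperbolic components are attached to it at infinitely many points.

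Suppose that there is a $C^1$ local equivalence from $\partial\cM$ to $J_f$. Then $f$ has infinitely many Fatou components. Among them are two Jordan domains $W_1$ and $W_2$, whose boundaries are $C^1$ outside a finite set and meet at a point $z$ where $\partial W_1$ is $C^1$.

By Sullivan's theorem \cite{Su}, after replacing $f$ by an iterate we may assume that the components $W_i'=f(W_i)$ are invariant. They are simply connected, being proper images of discs, and $\partial W_i'=f(\partial W_i)$. By Lemma~\ref{lem:fatou} neither of them is attracting or parabolic. So both are Siegel discs with locally connected boundary. Such a boundary is a Jordan curve on which $f$ is conjugate to an irrational rotation \cite[\S18]{Mi}. Both boundaries contain $v=f(z)$, so both equal the closure $C$ of the orbit of $v$. If $W_1'\neq W_2'$, these are the two sides of $C$ and there is no other Fatou component. Hence $W_1'=W_2'=:W$.

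Since $W$ is a Jordan domain and two different components of $f^{-1}(W)$ have $z$ on their boundary, $z$ is a critical point of $f$. The domain $W_1$ contains sectors at $z$ with opening arbitrarily close to $\pi$. So for every $\theta>0$, the complement of $W$ lies, near $v$, in a sector with vertex $v$ and opening $\theta$. As $f(W)=W$, the same is true at every point of the orbit of $v$, which is infinite. But all except finitely many points of $C=f(\partial W_1)$ are interior points of a $C^1$ arc in $C$, and such an arc does not fit into a thin sector. This contradiction completes the proof of Theorem~\ref{thm:M}.\qed

\end{document}
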